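\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbf{C}}
\newcommand{\IN}{\mathbf{N}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\alg}[1]{\mathcal{#1}}
\newcommand{\ox}{\otimes}
\newcommand{\vx}{\mathbin{\bar\otimes}}
\newcommand{\gx}{\mathbin{\hat\otimes}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ext}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
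\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title[De Finetti's Theorem without Commutation Relations]
{De~Finetti's Theorem without Commutation Relations:
Finite Entropy, Braidings and Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Exchangeability, spreadability, entropy, braided tensor categories,
noncommutative probability}
\subjclass{Primary 46L53, Secondary 46L37, 60G09}

\begin{abstract}
We prove a noncommutative De~Finetti theorem in which no relation between the
random variables is assumed. Suppose that the first $n$ terms of a tracial
exchangeable sequence generate an algebra of dimension at most $c^n$, or just of
entropy $O(n)$. Then the sequence is a mixture of i.i.d.\ Bose--Fermi sequences
coupled to one common system, and each component generates the fixed point
algebra of a uniquely determined compact group. A spreadable sequence with the
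same growth is a mixture of sequences which are i.i.d.\ with respect to a
unitary braided tensor category. Linear growth of the entropy cannot be replaced
by any faster rate. More generally, we show that these representations exist if
and only if the sequence satisfies an intrinsic condition which we call finite
statistics.
\end{abstract}

\maketitle
\tableofcontents

De~Finetti's theorem represents an exchangeable sequence of classical random
variables as a mixture of i.i.d.\ sequences. Ryll-Nardzewski \cite{RN57} showed
that it is enough for the sequence to be spreadable, that is, to have the same
distribution as its subsequences.

The noncommutative versions are of two kinds. Those of the first kind determine
the joint distribution, but they prescribe how variables with different indices
interact. The variables are assumed to commute \cite{Sto69,HM76,AL93}, to
anticommute \cite{CF12}, to commute up to a phase \cite{BJLW20}, to have
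vanishing crossing cumulants \cite{Leh06}, or to be invariant under quantum
permutations \cite{KS09}. Those of the second kind \cite{Kos10,DVR26} make no
such assumption. They yield a factorization property, which leaves a moment like
$\tau(X^{(1)}X^{(2)}X^{(1)}X^{(2)})$ undetermined. Moreover, spreadability no
longer implies exchangeability \cite{Kos10,GK09}.

Lehner \cite{Leh06} points out that a structure theorem needs some additional
hypothesis. We show that this hypothesis does not have to be algebraic: a bound
on the size of the generated algebras is enough. Consider a tracial exchangeable
sequence such that the entropy of its first $n$ terms is $O(n)$. Then, up to
mixtures,
\[
X^{(k)}=\pi(X)_{0k}\in P\vx(C\gx C\gx\cdots),
\]
where $\gx$ is the graded tensor product, the state is a product state, and
$\pi(X)_{0k}$ is a fixed element of $P\vx C$ placed on $P$ and the $k$th copy of
$C$. This is the analog of the classical formula $X_k=f(\alpha,\xi_k)$. The
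algebra generated by the sequence is exactly the fixed point algebra of a compact
group acting on all factors simultaneously. If the sequence is only spreadable,
the graded flip has to be replaced by the braiding of a unitary tensor category.
In this class the failure of Ryll-Nardzewski's theorem is therefore precisely the
difference between braidings and symmetries.

The entropy bound is used only to verify a condition which we call \emph{finite
statistics}, and this condition is necessary as well as sufficient. So we answer
for graded and braided tensor products the question which \cite{Leh06} treats for
amalgamated free products, namely which systems can be written in this form. We
assume throughout that the given state is a trace, although the states in the
model need not be.

The pattern of the result and the term ``finite statistics'' come from the theory
of superselection sectors \cite{DHR71}, and the group is obtained from the duality
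theorem of Doplicher and Roberts \cite{DR89}. Deligne's theorem \cite{Del02} is
an algebraic instance of a growth bound forcing Bose--Fermi symmetry. Braidings on
categories of bimodules have been constructed from locality in \cite{Jon23} and
from central sequences in \cite{CJP21}. Here we have neither, and the new step is
to derive the exchange relations from the distributional symmetry alone
(Lemma~\ref{lem:definetti}). The idea is to absorb variables into an infinite
reference family, in the spirit of the contraction arguments of \cite{Kal05}.
Fixed point algebras of the above type occur in Wassermann's subfactors
\cite{Was88} and in the study of Thoma's characters \cite{GK10,LPW19}. The
relation between entropy and index goes back to Pimsner and Popa \cite{PP86}.

Section~\ref{sec:prelim} contains the definitions and the precise statements.

In Section~\ref{sec:lemma} we construct the braiding, and in
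Section~\ref{sec:gauge} the compact group and the tensor product model.

In Section~\ref{sec:necessity} we show that finite statistics is necessary.

Section~\ref{sec:entropy} deduces finite statistics from finite entropy. The
appendix shows that the growth rate is optimal.

\section{Preliminaries and statement of main result}
\label{sec:prelim}

\subsection{Exchangeability and spreadability systems}

A trace on a von Neumann algebra is a faithful normal tracial state, and $\Ex_N$
is the trace preserving conditional expectation onto a subalgebra $N$. We write
$[n]=\{1,\dots,n\}$ and $\langle x,y\rangle=\tau(y^*x)$.

Let $\alg{A}$ be a separable unital $C^*$-algebra, and let $X\mapsto X^{(k)}$,
$k\in\IN$, be unital $*$-homomorphisms into a von Neumann algebra with trace
$\tau$. They form an \emph{exchangeability system} if the moments
\[
\tau(X_1^{(h(1))}X_2^{(h(2))}\dotsm X_n^{(h(n))})
\]
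do not change when $h$ is composed with an injection. They form a
\emph{spreadability system} if this holds for increasing injections.

The moments then make sense for indices in any countable linearly ordered set $S$.
The GNS construction gives a tracial von Neumann algebra $M_S$ generated by
elements $X^{(s)}$, $s\in S$. Every increasing injection $S\to T$ induces a trace
preserving embedding $M_S\to M_T$, and in the exchangeable case every injection
does. We put
\[
R=\IQ\setminus\{0\},\qquad R_-=\IQ\cap(-\infty,0),\qquad R_+=\IQ\cap(0,\infty).
\]

Let $\alg{Z}$ be the algebra of central elements of $M_\IQ$ which are fixed by all
order automorphisms of $\IQ$. The system is \emph{extremal} if $\alg{Z}=\IC$.
Disintegration over $\alg{Z}$ writes every system as a mixture of extremal ones,
its \emph{components}. The tail algebra of an extremal system need not be trivial.

\subsection{Bimodules}

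Let $N\subseteq Q$ be tracial von Neumann algebras with separable predual. The
right $N$-linear operators on $L^2(Q)$ form the basic construction
$\langle Q,e_N\rangle$. It carries the semifinite trace $\Tr(xe_Ny)=\tau(xy)$. We
have $\Tr(T)=\sum_j\langle T\eta_j,\eta_j\rangle$ for an orthonormal basis
$(\eta_j)$ of the right module $L^2(Q)$, and such a basis can be chosen in $Q$.
The right dimension of a closed submodule is the trace of its projection.

Following \cite{Pop06}, the inclusion is \emph{discrete} if $L^2(Q)$ is the closed
span of $N$-bimodules of finite right dimension. Equivalently, the positive
$N$-bimodular operators of finite trace have no common kernel.

Now let $N$ be a II$_1$ factor. The Hilbert $N$-bimodules of finite left and right
dimension form a rigid $C^*$-tensor category $\Bim(N)$ with finite dimensional
morphism spaces \cite{Bis97}. We identify such a bimodule with its space $E$ of
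bounded vectors. The tensor product is then the algebraic tensor product over $N$,
and $E$ has a finite \emph{basis} $(e_k)$, meaning that
$x=\sum_ke_k\langle e_k\,|\,x\rangle_N$ for $x\in E$. Inside $L^2(Q)$ the
$N$-valued inner product is $\Ex_N(e_k^*x)$.

A \emph{finite bimodule in $Q$} is an object of $\Bim(N)$ contained in $L^2(Q)$
whose bounded vectors all belong to $Q$. Let $Q^f\subseteq Q$ be the union of
these.

\begin{Lemma}
\label{lem:finite}
Sums, products and adjoints of finite bimodules in $Q$ are finite, so $Q^f$ is a
$*$-algebra. If $x\in Q$ and both $x$ and $x^*$ lie in the closed span of the
bimodules of finite right dimension, then $x\in(Q^f)''$. In particular,
$N\subseteq Q$ is discrete if and only if $Q^f$ is weakly dense.
\end{Lemma}

\begin{proof}
Let $H\in\Bim(N)$ and let $T:H\to L^2(Q)$ be a bounded bimodule map. As $T^*T$ has
finite spectrum, $TH$ belongs to $\Bim(N)$ and $T$ maps bounded vectors onto
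bounded vectors. Apply this to addition $E\oplus F\to Q$ and multiplication
$E\ox_NF\to Q$. The latter is $L^2$-bounded because $E$ has a finite basis in $Q$.
This proves the first assertion.

Next let $H\subseteq L^2(Q)$ be any object of $\Bim(N)$, with basis $(\xi_k)$.
Expanding $a\xi_k$ and $a^*\xi_k$ in the basis shows that
$w=\sum_k\xi_k\xi_k^*\in L^1(Q)$ commutes with every $a\in N$. Hence
$f_n=1_{[0,n]}(w)\in N'\cap Q$ and $f_n\xi_k\in Q$. So $f_nH$ is a finite bimodule
in $Q$, and $H$ lies in the closure of $Q^f$.

Let $z_r$, $z_l$ and $z$ project onto the closed spans of the bimodules whose
right, left, or both dimensions are finite. They are central in the algebra of
bimodule maps. It remains to show that $z_rz_l=z$. Otherwise there are bimodule
projections $p\le z_rz_l-z$ of finite right dimension and $q$ of finite left
dimension with $qp\ne0$. The right support of $qp$ lies under $p$ and is
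equivalent to a subprojection of $q$. So it lies under $z$, a contradiction.
\end{proof}

\subsection{Finite statistics and entropy}

\begin{Definition}
A spreadability system has \emph{finite statistics} if the inclusion
$M_R\subseteq M_\IQ$ is discrete.
\end{Definition}

For an exchangeability system this is the inclusion
$M_{\{2,3,\dots\}}\subseteq M_{\{1,2,\dots\}}$. Since $\alg{Z}\subseteq M_R$,
bimodule projections and their traces disintegrate, and almost every component
inherits finite statistics.

The entropy of a finite dimensional tracial algebra $A=\bigoplus_iM_{n_i}(\IC)$,
with minimal projections of trace $t_i$, is
\[
H(A)=-\sum_in_it_i\log t_i\le\log\dim A.
\]
A system has \emph{finite entropy} if all $M_{[n]}$ are finite dimensional and
$\liminf H(M_{[n]})/n<\infty$.

\begin{Example}
If variables with different indices commute, then the closure of $X^{(0)}M_R$ is
a bimodule of dimension at most one, so the statistics is finite. The same applies
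to Clifford generators. It also applies to the generators of the noncommutative
torus $u_ju_i=\zeta u_iu_j$, $i<j$, which are spreadable but not exchangeable for
$\zeta\ne\pm1$. A nontrivial reduced free power does not have finite statistics,
because $L^2(M_\IQ)\ominus L^2(M_R)$ is a multiple of the coarse bimodule.
\end{Example}

\begin{Example}
\label{ex:star}
Under any character of the infinite symmetric group the transpositions $(0\,k)$
are exchangeable \cite{GK10}. They have lifts to the infinite braid group which
are spreadable under any character \cite{GK09}. The entropy is finite for the
characters coming from Temperley--Lieb algebras or from unitary solutions of the
Yang--Baxter equation. In general the variables in these sequences do not commute
up to scalars.
\end{Example}

\subsection{Braided and graded products}

The next definition is the braided tensor product of algebras \cite{Maj95},
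written for bimodules.

\begin{Definition}
\label{def:braided}
Let $N\subseteq Q$ be discrete, with $N$ a II$_1$ factor. Let $\alg{T}$ be the
full subcategory of $\Bim(N)$ generated by the finite bimodules in $Q$ under
tensor products, subobjects and direct sums. Let $\beta$ be a unitary braiding on
$\alg{T}$. A sequence of trace preserving embeddings $x\mapsto x^{(k)}$ of $Q$
which agree on $N$ is \emph{braided i.i.d.}\ if
\begin{equation}
\label{eq:factor}
\Ex_N(x_1^{(1)}x_2^{(2)}\dotsm x_n^{(n)})=\Ex_N(x_1)\Ex_N(x_2)\dotsm\Ex_N(x_n),
\end{equation}
and if for $i<j$ and elements $x\in E$, $y\in F$ of finite bimodules in $Q$,
\begin{equation}
\label{eq:exchange}
y^{(j)}x^{(i)}=\sum_lx_l^{(i)}y_l^{(j)},
\qquad\text{where }\beta_{F,E}(y\ox x)=\sum_lx_l\ox y_l .
\end{equation}
\end{Definition}

Any word can be sorted by \eqref{eq:exchange} and then evaluated by
\eqref{eq:factor}. So these rules determine all moments, and the sequence is
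spreadable.

Let $C$ be a von Neumann algebra with a faithful normal state $\phi$, graded by a
state preserving automorphism of order at most two. Its \emph{graded power}
$D=C\gx C\gx\cdots$ is generated by copies of $C$ with
\[
d^{(j)}c^{(i)}=(-1)^{|c||d|}c^{(i)}d^{(j)}\quad(i\ne j),\qquad
\phi_D(c_1^{(1)}\dotsm c_n^{(n)})=\phi(c_1)\dotsm\phi(c_n).
\]
The state $\phi_D$ is faithful and its modular group acts factorwise. We write
$D_S$ for the power indexed by a set $S$. If $(P,\psi)$ is another von Neumann
algebra with a faithful normal state, let $x\mapsto x_{0k}$ be the embedding
$P\vx C\to P\vx D$ given by $p\ox c\mapsto p\ox c^{(k)}$.

\subsection{Statement of main result}

\begin{Theorem}
\label{thm:gauge}
For an extremal exchangeability system the following are equivalent.
\begin{enumerate}[(i)]
\item It has finite statistics.
\item There are $(P,\psi)$ and $(C,\phi)$ as above and a unital $*$-homomorphism
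$\pi$ from $\alg{A}$ to the centralizer of $\psi\ox\phi$, such that the elements
$\pi(X)_{0k}$ have the same joint distribution as the $X^{(k)}$.
\item There are data as in (ii), together with continuous state preserving actions
of a compact group $G$ on $P$ and $C$, such that $X^{(k)}\mapsto\pi(X)_{0k}$
extends to an isomorphism
\[
M_\IN\cong(P\vx D)^G .
\]
The action on $C$ is faithful, the grading of $C$ is given by a central element
$\kappa\in G$, and the $\kappa$-invariant part of the center of $P$ is trivial.
\end{enumerate}
The data $(G,\kappa,C,P,\pi)$ in (iii) are unique up to isomorphism.
\end{Theorem}

For commuting variables $G$ is trivial and $P=\IC$. This is the tracial case of
St{\o}rmer's theorem. For Clifford generators $G=\IZ_2$ and $P=C=\IC^2$. For the
transpositions of Example~\ref{ex:star}, with $d$ Thoma parameters $\alpha_i=1/d$,
we have $P=C=M_d(\IC)$ and $G=PU(d)$, and $\pi$ maps the generator to the flip.

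\begin{Theorem}
\label{thm:braided}
For an extremal spreadability system the following are equivalent.
\begin{enumerate}[(i)]
\item It has finite statistics.
\item There are a braided i.i.d.\ sequence of copies of an algebra $Q$ and a unital
$*$-homomorphism $\pi:\alg{A}\to Q$, such that the elements $\pi(X)^{(k)}$ have
the same joint distribution as the $X^{(k)}$.
\end{enumerate}
There is a canonical choice in (ii). Its braiding is a symmetry if and only if the
system is exchangeable.
\end{Theorem}

\begin{Theorem}
\label{thm:entropy}
A spreadability system of finite entropy has finite statistics. Hence it is a
mixture of systems as in Theorem~\ref{thm:braided}\,(ii). If it is exchangeable,
it is a mixture of systems as in Theorem~\ref{thm:gauge}\,(iii) in which $C$ is a
direct sum of type~I factors.
\end{Theorem}

\section{A De~Finetti Lemma}
\label{sec:lemma}

Fix an extremal spreadability system. Instead of conditioning on the tail algebra,
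we condition on an infinite family of further variables, placed on both sides of
the given ones. For a countable linearly ordered set $I$ form the ordered disjoint
sum
\[
\ext{I}=R_-+I+R_+ .
\]
Let $\Gamma$ be the countable group of increasing piecewise linear bijections of
$\IQ$ which have finitely many breakpoints and are the identity near $0$ and near
$\pm\infty$. It acts on $\ext{I}$, fixing $I$ pointwise. Two finite subsets of $R$
with the same numbers of negative and of positive elements lie in the same orbit.
Put
\[
N=M_R\rtimes\Gamma,\qquad Q_I=M_{\ext{I}}\rtimes\Gamma,\qquad Q=M_\IQ\rtimes\Gamma .
\]
Thus $Q=Q_I$ when $I$ is a point. Increasing injections $I\to J$ induce embeddings
$Q_I\to Q_J$ which fix $N$. In particular we have embeddings $x\mapsto x^{(k)}$ of
$Q$ into $Q_\IN$. Let $L\Gamma\subseteq N$ be the group von Neumann algebra.

\begin{Lemma}
\label{lem:reference}
\begin{enumerate}[(a)]
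\item $N$ is a II$_1$ factor.
\item If the system is exchangeable, then $(L\Gamma)'\cap Q_\IN=M_\IN$.
\item If the system has finite statistics, then $N\subseteq Q$ is discrete.
\end{enumerate}
\end{Lemma}

\begin{proof}
The conjugates of a nontrivial element of $\Gamma$ have infinitely many different
supports. Comparing Fourier coefficients therefore gives
$(L\Gamma)'\cap Q_I=M_{\ext{I}}^\Gamma$.

(a) Since $R\cong\IQ$ as an ordered set, it suffices by extremality to show that
each $x\in M_R^\Gamma$ is fixed by every order automorphism $g$ of $R$. Choose a
polynomial $w(s,t)$, with increasing index tuples $s$ in $R_-$ and $t$ in $R_+$,
such that $\norm{x-w(s,t)}_2<\eps$. By invariance this holds for all such tuples.
Hence $\norm{w(s',t')-w(s'',t'')}_2<2\eps$ if $s',s''$ are negative and $t',t''$
are positive. By spreadability the same is true whenever
$s'\cup s''<t'\cup t''$. Take $s''=gs$ and $t''=gt$, and take $s'$ far to the left
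and $t'$ far to the right. We obtain $\norm{g(x)-x}_2<4\eps$.

(b) Approximate $x\in M_{\ext{\IN}}^\Gamma$ within $\eps$ by a polynomial $w(s,t)$
with $s$ in $R$ and $t$ in $\IN$. Choose $\gamma\in\Gamma$ with $\gamma s$ disjoint
from $s$. Then $\norm{w(s,t)-w(\gamma s,t)}_2<2\eps$. By exchangeability we may
replace $\gamma s$ by a tuple in $\IN$ disjoint from $t$. So $x$ is within $3\eps$
of $M_\IN$.

(c) Let $x=X^{(0)}$, and let $e$ be the Jones projection of $M_R\subseteq M_\IQ$.
By assumption $\Tr$ is semifinite on $M_R'\cap\langle M_\IQ,e\rangle$. Let $T$ be
the $\Tr$-preserving conditional expectation of $xex^*$ onto this algebra. It has
finite trace, and it commutes with $\Gamma$ because $xex^*$ does. Its kernel
projection $p$ satisfies
\[
\norm{px}_2^2=\Tr(p\,xex^*)=\Tr(pT)=0 .
\]
Hence $x$ lies in the closed span of the spectral subspaces $K$ of $T$ belonging to
intervals $[\eps,\infty)$. These are $\Gamma$-invariant $M_R$-bimodules of finite
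right dimension. The closure of $KN$ is then an $N$-bimodule of the same right
dimension. The same argument applies to $x^*$, so $x\in(Q^f)''$ by
Lemma~\ref{lem:finite}. These elements and $N$ generate $Q$.
\end{proof}

\begin{Lemma}
\label{lem:definetti}
Let $E\subseteq Q_I$ and $F\subseteq Q_J$ be finite bimodules. The following hold
in $Q_{I+J}$.
\begin{enumerate}[(a)]
\item $\Ex_{Q_J}\Ex_{Q_I}=\Ex_{Q_I}\Ex_{Q_J}=\Ex_N$. Hence multiplication gives
unitary bimodule maps $E\ox_NF\to EF$ and $F\ox_NE\to FE$.
\item $FE=EF$.
\item The resulting unitary $\beta_{F,E}:F\ox_NE\to E\ox_NF$ is natural with
respect to all bimodule maps between finite bimodules in $Q_I$, and likewise in
$Q_J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Enlarging $I$ and $J$, we may assume that they are copies of $\IQ\cap[0,1)$ and
$\IQ\cap(0,1]$. We absorb $J$ into $R_+$. Define an order isomorphism
$\theta_n:\ext{I+J}\to\ext{I}$ to be the identity on $R_-+I$, and
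\[
\theta_n(j)=\frac{j}{2n}\in R_+\quad(j\in J),\qquad
\theta_n(t)=\max\Bigl(t,\frac t2+\frac1{2n}\Bigr)\in R_+\quad(t\in R_+).
\]
Conjugation by $\theta_n$ embeds $\Gamma$ into itself. So we get trace preserving
embeddings $\theta_n:Q_{I+J}\to Q_I$, and
\begin{equation}
\label{eq:theta}
\theta_n(Q_J)\subseteq N,\qquad
\theta_n\Ex_{Q_J}=\Ex_N\theta_n,\qquad
\norm{\theta_n(x)-x}_2\to0\quad(x\in Q_I).
\end{equation}
The first two properties hold because $\theta_n\ext{J}=R$. The last holds because
every element of $\Gamma$ and every point of $\ext{I}$ is eventually fixed. In the
same way $I$ can be absorbed into $R_-$.

(a) For $x\in Q_I$ we have
$\norm{\Ex_{Q_J}x}_2=\norm{\Ex_N\theta_n(x)}_2\to\norm{\Ex_Nx}_2$. As
$N\subseteq Q_J$, it follows that $\Ex_{Q_J}x=\Ex_Nx$. The other identity is the
adjoint of this one. For $x,x'\in E$ and $y,y'\in F$ we now get
\[
\Ex_N(y^*x^*x'y')=\Ex_N(y^*\Ex_N(x^*x')y'),
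\]
which is the inner product of $E\ox_NF$. The other order is the same.

(b) Let $(e_k)$ be a finite basis of $E$. For $x\in E$ and $a\in Q_J$ put
\[
r=ax-\sum_ke_k\Ex_{Q_J}(e_k^*ax).
\]
The sum is finite and all factors are bounded. So by \eqref{eq:theta} the element
$\theta_n(r)$ differs by $o(1)$ in $L^2$ from
\[
\theta_n(a)x-\sum_ke_k\Ex_N(e_k^*\theta_n(a)x).
\]
This is zero, since $\theta_n(a)x\in NE=E$. As $\theta_n$ is isometric, $r=0$.

We have shown that $Q_JE\subseteq EQ_J$. Absorbing $I$ instead gives
$Q_IF^*\subseteq F^*Q_I$, that is, $FQ_I\subseteq Q_IF$. For $a\in F$ we therefore
have $e_k^*ax\in Q_IF$, and $\Ex_{Q_J}(e_k^*ax)\in F$ by (a). The equation $r=0$
now says that $FE\subseteq EF$. Apply this to $E^*$ and $F^*$ and take adjoints to
get the reverse inclusion.

(c) Let $S:E\to E'$ be a bimodule map, where $E'\subseteq Q_I$ is finite. For
$x\in E$, $x'\in E'$ and $a,b\in F$, two applications of \eqref{eq:theta} give
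\begin{align*}
\langle a\,S(x),x'b\rangle
&=\lim_n\langle\theta_n(a)S(x),x'\theta_n(b)\rangle\\
&=\lim_n\langle\theta_n(a)x,S^*(x')\theta_n(b)\rangle
=\langle ax,S^*(x')b\rangle .
\end{align*}
The middle equality holds because $\theta_n(a),\theta_n(b)\in N$. Thus
$\beta_{F,E'}(1\ox S)=(S\ox1)\beta_{F,E}$. Absorbing $I$ shows in the same way that
$\beta_{F,E}^{-1}$ is natural in $F$.
\end{proof}

\begin{proof}[First part of the proof of Theorem~\ref{thm:braided}]
Assume finite statistics. By Lemma~\ref{lem:reference} the inclusion $N\subseteq Q$
is as in Definition~\ref{def:braided}. Let $\alg{T}$ be its category. Call an
object \emph{realizable} if it is isomorphic to a finite bimodule in some $Q_I$.
This property passes to subobjects, and by Lemma~\ref{lem:definetti}\,(a) to tensor
products. So every object of $\alg{T}$ is a direct sum of realizable ones, and it is
enough to construct a braiding on these.

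Choose realizations $E\subseteq Q_I$ and $F\subseteq Q_J$, and take the unitary
$\beta_{F,E}$ of Lemma~\ref{lem:definetti}. It does not change when $I$ or $J$ is
enlarged. Two bimodules in $Q_I$ and $Q_{I'}$ can both be placed in $Q_{I+I'}$.
Hence part (c) of the lemma shows that $\beta$ is independent of the realizations
and natural in both variables.

For the hexagon identities take a third finite bimodule $L\subseteq Q_K$. Realize
$E\ox_NF$ as $EF\subseteq Q_{I+J}$. The two maps
\[
\beta_{L,E\ox F}\quad\text{and}\quad(1\ox\beta_{L,F})(\beta_{L,E}\ox1)
\]
from $L\ox_NE\ox_NF$ to $E\ox_NF\ox_NL$ both preserve the value of the product in
$Q_{I+J+K}$. Multiplication is injective on $E\ox_NF\ox_NL$, so they coincide. The
other hexagon identity follows in the same way.

The copies of $Q$ in $Q_\IN$ satisfy \eqref{eq:exchange} by the definition of
$\beta$, and \eqref{eq:factor} by Lemma~\ref{lem:definetti}\,(a) and induction. With
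$\pi(X)=X^{(0)}$ this proves (i)$\Rightarrow$(ii).

If the system is exchangeable, the obvious bijection $I+J\to J+I$ induces an
isomorphism $Q_{I+J}\to Q_{J+I}$. Then $\beta_{E,F}=\beta_{F,E}^{-1}$, so $\beta$ is
a symmetry.
\end{proof}

\begin{Remark}
Lemma~\ref{lem:definetti} does not use finite statistics. So every extremal
spreadability system determines a unitary braided category and a braided i.i.d.\
sequence, formed by the copies of $(Q^f)''$. Finite statistics ensures that this
sequence contains the original one.
\end{Remark}

\section{The gauge group}
\label{sec:gauge}

For a compact group $G$ let $\Rep G$ be the category of its finite dimensional
unitary representations. A central element $\kappa$ with $\kappa^2=1$ grades them,
and defines the symmetry $v\ox w\mapsto(-1)^{|v||w|}w\ox v$, the \emph{graded flip}.
If $G$ acts on an algebra $\alg{P}$ with fixed point algebra $N$, the
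\emph{spectral functor} is $\Phi(V)=(\alg{P}\ox V)^G$. Its $N$-valued inner product
and its tensor structure are given by
\[
\langle p\ox v\,|\,p'\ox v'\rangle_N=p^*p'\langle v',v\rangle,\qquad
(p\ox v)\ox(p'\ox w)\mapsto pp'\ox v\ox w .
\]
We use three known results.
\begin{enumerate}[(A)]
\item \cite{DR89}, see also \cite{Mug07}. A rigid $C^*$-tensor category with simple
unit, subobjects, direct sums and a unitary symmetry is equivalent to $\Rep G$ with
the graded flip, for some $(G,\kappa)$. Every unitary symmetric tensor equivalence
between two categories of this form comes, up to unitary monoidal isomorphism, from
an isomorphism of the pairs $(G,\kappa)$.
\item \cite{Nes14}. Every unitary tensor functor from $\Rep G$ to the
correspondences over a unital $C^*$-algebra $N$ is the spectral functor of an action
of $G$ on a $C^*$-algebra with fixed point algebra $N$. The action is unique up to
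isomorphism.
\item \cite{Rob76}, see also \cite[Section~3]{ILP98}. Let $G$ act faithfully on a
von Neumann algebra with separable predual in which the fixed point algebra $N$ has
trivial relative commutant. Then the spectral functor is a fully faithful unitary
tensor functor. For a II$_1$ factor $N$ it takes values in $\Bim(N)$; this case
reduces to the properly infinite one by tensoring with $B(\ell^2)$.
\end{enumerate}
If a spectral functor is a unitary tensor functor, then
\begin{equation}
\label{eq:saturated}
\Phi(V)\,(\alg{P}\ox1)=\alg{P}\ox V .
\end{equation}
Indeed, for an orthonormal basis $(v_k)$ of $V$ the element
$1\ox\sum_kv_k\ox\bar v_k$ lies in the image of $\Phi(V)\ox_N\Phi(\bar V)$. Pairing
its last leg with $\bar v_k$ shows that $1\ox v_k$ belongs to the left hand side.

\begin{Proposition}
\label{prop:symmetric}
Suppose that the system has finite statistics and that $\beta$ is a symmetry. Then
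there are a pair $(G,\kappa)$ and von Neumann algebras $\tilde P\supseteq N$ and $C$,
with actions of $G$ and faithful normal invariant states, such that
\[
Q\cong(\tilde P\vx C)^G,\qquad Q_\IN\cong(\tilde P\vx D)^G .
\]
These isomorphisms preserve the states, send $a\in N$ to $a\ox1$, and send $x^{(k)}$
to $x_{0k}$. The action on $C$ is faithful.
\end{Proposition}

\begin{proof}
\emph{Step 1. The algebra $\tilde P$.} By (A) there is a unitary tensor equivalence
$\Phi:\Rep G\to\alg{T}$ which takes the graded flip to $\beta$. By (B) it is the
spectral functor of an action. Let $\alg{P}$ be the $*$-algebra of $G$-finite
elements of this action. Let $\psi$ be the average over $G$ followed by $\tau$, and
let $\tilde P$ be the weak closure of $\alg{P}$ in the GNS representation. The
algebra $N$ acts normally, since it does so on each $\Phi(V)$. Therefore
$\tilde P^G=N$, and $\psi$ is faithful on $\tilde P$.

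\emph{Step 2. The algebra $C$.} Write each finite bimodule in $Q$ as $\Phi(V)$. As
$\Phi$ is fully faithful, inclusions of bimodules correspond to isometric
intertwiners. The direct limit of the spaces $V$ is a pre-Hilbert space $C_0$ with
\[
Q^f=(\alg{P}\ox C_0)^G .
\]
The multiplication maps $E\ox_NF\to EF$ and the inclusion $N\to Q^f$ are bimodule
maps. They correspond to an associative equivariant product on $C_0$ with a unit $1$
of norm one, and $Q^f$ is a subalgebra of $\alg{P}\ox C_0$. Since the finite
bimodules in $Q$ generate $\alg{T}$, the group acts faithfully on $C_0$.

Let $\alg{K}$ be the completion of $C_0$. The map $x\ox p\mapsto x(p\ox1)$ is
isometric from $Q^f\ox_N\alg{P}$ to $L^2(\tilde P)\ox\alg{K}$, and it has dense range
by \eqref{eq:saturated}. The completion of its domain is the space
$Q\ox_NL^2(\tilde P)$ induced by means of $\Ex_N$. So we get a faithful normal
representation $\lambda$ of $Q$ on $L^2(\tilde P)\ox\alg{K}$. On $\alg{P}\ox C_0$ it
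is given by
\[
\lambda\Bigl(\sum_kp_k\ox c_k\Bigr)=\sum_kp_k\ox L(c_k),
\]
where $L$ is left multiplication in $C_0$.

Apply the functionals $\psi(p'\,\cdot\,p)$, with $p,p'\in\alg{P}$, to the first leg
of $\lambda(Q^f)$. The results span a self-adjoint space of bounded operators
contained in $L(C_0)$. By \eqref{eq:saturated} this space is all of $L(C_0)$. Thus
$L(C_0)$ is a $*$-algebra of bounded operators, which we identify with $C_0$. Let $C$
be its weak closure and $\phi$ the vector state of $1$.

Averaging over $G$ shows that $(\alg{P}\ox C_0)^G$ is weakly dense in
$(\tilde P\vx C)^G$. Hence $\lambda(Q)=(\tilde P\vx C)^G$. Under $\lambda$ the
expectation $\Ex_N$ becomes $\mathrm{id}\ox\phi$, so $\tau$ becomes $\psi\ox\phi$.
The support $s$ of $\phi$ is $G$-invariant. Therefore $1\ox s$ is a projection of
trace one in $\lambda(Q)$, and $\phi$ is faithful.

\emph{Step 3. The graded power.} Grade $C$ by $\kappa$. For
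$x=\sum_kp_k\ox c_k$ and $y=\sum_lq_l\ox d_l$ in $Q^f$, with homogeneous second legs,
and for $i<j$, we have
\[
y_{0j}x_{0i}=\sum_{k,l}(-1)^{|c_k||d_l|}\,q_lp_k\ox c_k^{(i)}d_l^{(j)} .
\]
As $\Phi$ takes the graded flip to $\beta$, this is \eqref{eq:exchange}. Rule
\eqref{eq:factor} holds with $\mathrm{id}\ox\phi_D$ in place of $\Ex_N$. So the
$x_{0k}$ have the same moments as the $x^{(k)}$. The states are faithful, hence
$x^{(k)}\mapsto x_{0k}$ extends to a normal embedding of $Q_\IN$. Because $\Phi$ is a
tensor functor, the products $(x_1)_{01}\dotsm(x_n)_{0n}$ span
$(\alg{P}\ox C_0^{\ox n})^G$. The image is therefore $(\tilde P\vx D)^G$.
\end{proof}

The sequence $x_{0k}$ is exchangeable. So a system whose braiding is a symmetry is
exchangeable, as asserted in Theorem~\ref{thm:braided}.

\begin{proof}[First part of the proof of Theorem~\ref{thm:gauge}]
Clearly (iii) implies (ii). We prove that (i) implies (iii), and uniqueness.

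\emph{Existence.} Apply Proposition~\ref{prop:symmetric} and put
$P=(L\Gamma)'\cap\tilde P$. Take relative commutants of $L\Gamma$. By
Lemma~\ref{lem:reference}\,(b) we get $M_\IN\cong(P\vx D)^G$, and $X^{(0)}\in Q$
becomes an element $\pi(X)\in P\vx C$. The fixed point algebra is invariant under the
modular group and the state is tracial on it. Hence it lies in the centralizer.

Let $W$ be an irreducible $G$-subspace of the $\kappa$-invariant center of $P$. The
representation on $C_0$ is faithful and self-conjugate, so $\bar W$ occurs in some
$C_0^{\ox n}\subseteq D$. For trivial $W$ take $n=0$. Let $\zeta\in M_\IN$ be a
nonzero invariant element of $W\ox\bar W$. Its first legs are central and its second
legs are even, so it commutes with $X^{(k)}$ for $k>n$. It is also fixed by the
permutations of $\{n+1,n+2,\dots\}$, so it lies in $M_{\IN\setminus\{k\}}$ for such
$k$. Transposing $k$ with the points of $R$ shows that $\zeta$ commutes with $M_R$,
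and hence with $N$. Thus $\Phi(\bar W)$ has a nonzero central vector. Since $\Phi$ is
full, $W$ is trivial. Then $\zeta$ lies in the center of $N$, and $W=\IC1$.

\emph{Uniqueness.} Take any data as in (iii). We show that they arise from the
construction just given. For two graded algebras, the even parts of the ordinary and
of the graded tensor product are isomorphic. The isomorphism fixes
$\text{even}\ox\text{even}$ and multiplies $\text{odd}\ox\text{odd}$ by $\sqrt{-1}$.
Using it once in each direction in $M_{\ext{I}}=(P\vx D_{\ext{I}})^G$, we obtain
\[
Q_I=(\tilde P\vx D_I)^G,\qquad\text{where }\tilde P=(P\gx D_R)\rtimes\Gamma .
\]
Here $\tilde P^G=N$. As in Lemma~\ref{lem:reference},
$(L\Gamma)'\cap\tilde P=(P\gx D_R)^\Gamma=P$.

Let $z\in N'\cap\tilde P\subseteq P$ be homogeneous. Every irreducible representation
of $G$ occurs in $D_R$. So the first legs of the invariant tensors
$\sum_kp_k\gx d_k\in M_R$ span a dense subspace of $P$. Since $z$ commutes with these
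tensors, it commutes with $P$ in the graded sense. If $z$ is odd, then $zz^*=-z^*z$
and $z=0$. If $z$ is even, it is scalar by assumption. Thus (C) applies, and the
spectral functor $\Phi$ of $\tilde P$ is fully faithful.

By fullness the objects of $\Bim(N)$ in $L^2(Q)$ are the $\Phi(V)$, with
$V\subseteq L^2(C)$ finite dimensional and invariant. By \eqref{eq:saturated} such an
object lies in $Q$ exactly if $V\subseteq C$. These $V$ generate $\Rep G$, so $\Phi$
is an equivalence onto $\alg{T}$. The computation in Step~3 shows that it takes the
graded flip to $\beta$. By (A) the group $G$, the element $\kappa$ and the functor
$\Phi$ are determined by the system up to isomorphism. By (B) so is $\tilde P$.
Step~2 then returns $C$ and $\pi$, and finally $P=(L\Gamma)'\cap\tilde P$.
\end{proof}

\begin{Corollary}
Suppose that an exchangeability system gives an irreducible subfactor
$M_{\{2,3,\dots\}}\subseteq M_\IN$ of finite index. Then the index equals $\dim C$. In
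particular it is an integer.
\end{Corollary}

\begin{proof}
The subfactor $N\subseteq Q$ has the same index. It is irreducible because
$N'\cap Q\subseteq M_R'\cap M_\IQ$. So the index is the dimension of $L^2(Q)=\Phi(C)$
in the category $\alg{T}$, and the equivalence $\Phi$ preserves dimensions.
\end{proof}

\section{Necessity of finite statistics}
\label{sec:necessity}

\begin{proof}[End of the proofs of Theorems~\ref{thm:gauge} and~\ref{thm:braided}]
We show in both theorems that (ii) implies (i). Extend the model to the index set
$\IQ$. Let $\hat M$ be $P\vx D_\IQ$ in the graded case, and the algebra generated by
all $Q^{(q)}$ in the braided case. Let $\hat N\subseteq\hat M$ be obtained by omitting
the index $0$. Denote by $\Omega$ the cyclic vector, by $\sigma$ the modular group, by
$\hat\Ex$ the state preserving expectation onto $\hat N$, and by $\hat e$ its Jones
projection. The algebra $M_\IQ$ lies in the centralizer of $\hat M$.

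\emph{Step 1. A commuting square.} Let $x$ be a word in the generators of $\hat M$,
and let $x_t$ be obtained from it by replacing the index $0$ by $t\ne0$. For every
word $y$ in $\hat N$ we have
$\langle x_t\Omega,y\Omega\rangle=\langle x\Omega,y\Omega\rangle$ once $t$ is small.
Hence $x_t\Omega\to\hat\Ex(x)\Omega$ weakly as $t\to0$. If $x$ is a word in the
$X^{(q)}$, then $x_t\in M_R$. It follows that $\hat\Ex$ restricts to $\Ex_{M_R}$ on
$M_\IQ$.

In the braided case the vectors $x^{(t)}-\Ex_N(x)$, for fixed $x\in Q$, are pairwise
orthogonal by \eqref{eq:factor}. So the same argument gives
$\hat\Ex(x^{(0)})=\Ex_N(x)$.

\emph{Step 2. A trace estimate.} Let $c\in\hat M$ be analytic for $\sigma$ and put
$d=\sigma_{-i/2}(c)$. The compression $T_c$ of $c\hat ec^*$ to $L^2(M_\IQ)$ is right
$M_R$-linear. Let $(\eta_j)\subseteq M_\IQ$ be an orthonormal basis over $M_R$. By
Step~1 the operators $\eta_j\hat e\eta_j^*$ are pairwise orthogonal projections. For
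analytic $y$ we have $\norm{y\Omega}=\norm{\sigma_{i/2}(y)^*\Omega}$. As $\sigma$ fixes
$\eta_j$ and commutes with $\hat\Ex$, this gives
\[
\Tr(T_c)=\sum_j\norm{\hat\Ex(c^*\eta_j)\Omega}^2
=\sum_j\norm{\hat\Ex(\eta_j^*d)\Omega}^2\le\norm{d\Omega}^2<\infty .
\]

\emph{Step 3. Enough bimodules.} We find projections of the form
$\sum_kc_k\hat ec_k^*$, with finitely many analytic $c_k$, which commute with $\hat N$
and whose ranges span $L^2(\hat M)$.

In the graded case take $c^{(0)}\hat e(c^{(0)})^*$, where $c\in C$ is homogeneous and
analytic with $\phi(c^*c)=1$. Its range is the closure of $c^{(0)}\hat N\Omega$, and
$\hat Nc^{(0)}=c^{(0)}\hat N$.

In the braided case take $c_k=e_k^{(0)}$, where $(e_k)$ is a basis of a finite
bimodule $E$ in $Q$. By Step~1 this gives the projection onto the closure of
$E^{(0)}\hat N\Omega$. By \eqref{eq:exchange} and the surjectivity of $\beta$ we have
$F^{(q)}E^{(0)}=E^{(0)}F^{(q)}$ for every finite $F$ and every $q\ne0$. So these
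subspaces are invariant under $\hat N$ and span $L^2(\hat M)$.

The compressions of these projections to $L^2(M_\IQ)$ are positive $M_R$-bimodular
operators. They have finite trace by Step~2, and they have no common kernel. Thus
$M_R\subseteq M_\IQ$ is discrete.
\end{proof}

\section{An entropy inequality}
\label{sec:entropy}

For $b\in M_R'\cap M_\IQ$ let $\rho(b)$ be right multiplication by $b$ on
$L^2(M_\IQ)$. It is an $M_R$-bimodular operator.

\begin{Proposition}
\label{prop:entropy}
Suppose that a spreadability system has finite entropy, and let
$h>2\liminf H(M_{[n]})/n$. Then for every $K>1$ there is $b\in M_R'\cap M_\IQ$ with
\begin{equation}
\label{eq:b}
0\le b\le1,\qquad\tau(1-b)\le\frac{h}{\log K},\qquad\Tr(\rho(b))\le K .
\end{equation}
\end{Proposition}

\begin{proof}
Let $A=\bigoplus_iM_{n_i}(\IC)$ have minimal central projections $p_i$ and minimal
projections of trace $t_i$. Put
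\[
w_A=\sum_i\frac{n_i}{t_i}\,p_i,\qquad\tilde H(A)=\tau(\log w_A).
\]
Since $n_it_i\le1$, we have $0\le\tilde H(A)\le2H(A)$. Hence
$\tilde H(M_{[n+1]})-\tilde H(M_{[n]})\le h$ for infinitely many $n$, and we consider
only these $n$.

Exhaust $R$ by an increasing sequence of sets $S_n$ with $n$ elements. Put
\[
B=M_{S_n}\subseteq A=M_{S_n\cup\{0\}} .
\]
Let $m_j$, $q_j$ and $s_j$ be the block sizes, central projections and weights of $B$,
and let $\lambda_{ij}$ be the multiplicities of the inclusion. If $\lambda_{ij}\ne0$,
then $n_i\ge m_j$ and $s_j\ge t_i$. Therefore $z=w_Aw_B^{-1}\in B'\cap A$ satisfies
$z\ge1$ and $\tau(\log z)\le h$. For $f=1_{[1,K]}(z)$ Markov's inequality gives
$\tau(1-f)\le h/\log K$.

As a right $B$-module, $Ap_iq_j$ consists of $n_i\lambda_{ij}$ copies of a simple
module of dimension $s_j$. Since $\tau(p_iq_j)=t_i\lambda_{ij}m_j$, its dimension is
\[
n_i\lambda_{ij}s_j=\tau(zp_iq_j).
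\]
So $Af$ has dimension $\tau(zf)\le K$ over $B$. The right $M_R$-module generated by a
simple summand of dimension $s_j$ has dimension at most $s_j$. Thus the projection
$T_n$ onto the closure of $AfM_R$ has $\Tr(T_n)\le K$. It commutes with left
multiplication by $A$. Its range contains $f$, so $\langle T_n1,1\rangle\ge\tau(f)$.

A weak limit point $T$ of the $T_n$ commutes with left multiplication by $M_\IQ$ and
right multiplication by $M_R$. Hence $T=\rho(b)$ with $b\in M_R'\cap M_\IQ$. Now
\eqref{eq:b} follows from the lower semicontinuity of $\Tr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
As $K\to\infty$, the operators $\rho(b)$ tend strongly to the identity. So the system
has finite statistics, and Theorems~\ref{thm:gauge} and~\ref{thm:braided} apply to
almost every component.

It remains to describe $C$. The entropy is a concave function of the trace, so by
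Fatou's lemma almost every component has finite entropy. We may therefore assume that
the system is extremal. The elements $b$ satisfying \eqref{eq:b} form a closed convex
$\Gamma$-invariant subset of $L^2(M_\IQ)$. Take the one of least norm, which is
$\Gamma$-invariant. Then $f=1_{[1/2,1]}(b)$ lies in $N'\cap Q$, we have
$\tau(1-f)\le2h/\log K$, and $L^2(Q)f$ has right dimension at most $2K$ over $N$. The
self-adjoint bimodule $fL^2(Q)f$ therefore belongs to $\Bim(N)$.

Since $\Phi$ is full, the bimodule map $N\to Nf$ comes from an intertwiner. Thus
$f=1\ox f_0$ for an invariant projection $f_0\in C_0$. The bimodule $fL^2(Q)f$ has
finite length and contains $\Phi(V)$ for every finite dimensional invariant
$V\subseteq f_0C_0f_0$. Hence $f_0Cf_0$ is finite dimensional. As $\phi(f_0)\to1$ for
$K\to\infty$, the minimal projections of $C$ have supremum $1$.
\end{proof}

\section{Appendix: Linear growth is optimal}

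\begin{Proposition}
For every sequence $\omega_n\to\infty$ there is an extremal exchangeability system
without finite statistics such that all $M_{[n]}$ are finite dimensional and
$H(M_{[n]})=o(n\omega_n)$.
\end{Proposition}

\begin{proof}
Let $\Lambda=\bigoplus_{l\ge1}\IZ_2$, with generators $g_l$. Let $\xi_k$ be random
positive integers with a common law $(p_l)$ of full support. Let $Y_g^{(k)}$,
$g\in\Lambda$, be uniform random signs. All these variables are taken independent. The
group $\Lambda$ acts by translating the index $g$. In the crossed product, with
canonical unitaries $u_g$, consider the pairs of symmetries
\[
U^{(k)}=\sum_l1_{\{\xi_k=l\}}u_{g_l},\qquad Y^{(k)}=Y^{(k)}_0 .
\]
They form an exchangeability system. By the Hewitt--Savage law an invariant element
lies in $L\Lambda$. If it also commutes with $Y^{(0)}$, it is scalar. So the system is
extremal.

The first $n$ pairs generate a quotient of the finite group $\IZ_2^n\wr\IZ_2^n$, so
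$M_{[n]}$ is finite dimensional. Given $\xi_1,\dots,\xi_n$, with maximum $r$, they
generate an algebra of dimension at most $2^{r+n2^r}$. For every $L$ we therefore have
\[
H(M_{[n]})\le-n\sum_lp_l\log p_l+2n\Bigl(2^L+n\sum_{l>L}2^lp_l\Bigr).
\]
Choose $L_n\to\infty$ with $2^{L_n}=o(\omega_n)$. Then choose $(p_l)$ decreasing so
quickly that $\sum_{l>L_n}2^lp_l\le1/n$ for large $n$. This gives the entropy bound.

Let $e$ be the Jones projection of $M_R\subseteq M_\IQ$. Put $Y=Y^{(0)}$,
$v_m=U^{(1)}\dotsm U^{(m)}\in M_R$ and $T_m=v_mYeYv_m^*$. For $m<m'$, integrating over
the signs with index $0$ gives
\[
\Tr(T_mT_{m'})=\norm{\Ex_{M_R}(Yv_m^*v_{m'}Y)}_2^2
\le\operatorname{Prob}(g_{\xi_{m+1}}+\dots+g_{\xi_{m'}}=0).
\]
This is a return probability of a random walk whose steps generate an infinite group,
so it tends to zero as $m'-m\to\infty$. Hence the Ces\`aro means of the $T_m$ tend to
zero in $L^2(\Tr)$. If $p$ is a bimodule projection of finite trace, then
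$\Tr(pT_m)=\norm{pY}_2^2$ for every $m$. Thus $pY=0$, and the statistics is not finite.
\end{proof}

\end{document}
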